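\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{Dimension of the boundary of Brownian bubbles\\ in any number of parameters and at all levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $N\ge2$ and let $Y$ be an $N$-parameter additive Brownian motion or Brownian sheet. We prove that almost surely, for all $q\in\R$ at once, the boundary of each component of $\{Y>q\}$ has Hausdorff and packing dimension $N-(1+\lambda)/2$. Here $\lambda$ is the smallest positive zero of an explicit polynomial of degree $2N$. The case of two parameters and one fixed level is a theorem of Dalang and Mountford.
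\end{abstract}

\noindent MSC 2020: 60G60, 60G17, 60G15. Key words: Brownian sheet, bubbles, level sets, Az\'ema--Yor martingale.

\tableofcontents

\section{Introduction}

Fix $N\ge2$. We study two Gaussian random fields with $N$ parameters. The first is {\em additive Brownian motion} (ABM),
$$
 X(t)=Z_1(t_1)+\cdots+Z_N(t_N),\qquad t\in T=\R^N,
$$
where the $Z_i$ are independent two-sided Brownian motions vanishing at $0$. The variance of $Z_i(1)$ is called the {\em speed} of $Z_i$, and $X$ is {\em standard} if all speeds are $1$. The second is the {\em Brownian sheet} $W$, the continuous centered Gaussian field with
$$
 E(W(s)W(t))=\prod_{i=1}^N\min(s_i,t_i),\qquad s,t\in T=\,]0,\infty[^N .
$$
Throughout, $Y$ stands for either a standard ABM or the Brownian sheet. An {\em upwards $q$-bubble} is a connected component of $\{t\in T:Y(t)>q\}$. Downwards bubbles are the upwards bubbles of $-Y$, so we only discuss upwards ones and call them $q$-bubbles.

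Level sets of the Brownian sheet have dimension $N-\frac12$; for uniformity in the level, see Adler \cite{adler}. Much of what is known about individual bubbles concerns $N=2$. Kendall \cite{kendall} showed that the level set is disconnected at a typical point. Dalang and Walsh described the sheet near certain points of a level set \cite{DW0}, and introduced an algorithm that finds the highest point of a bubble of ABM \cite{DW}. Mountford \cite{M} proved that the dimension of the boundary of a bubble belongs to $[\frac54,\frac32[$. Dalang and Mountford \cite{DM} then determined it: for $N=2$ and fixed $q$, almost surely, the boundary of each $q$-bubble of $Y$ has Hausdorff dimension
\begin{equation}\label{DMvalue}
 \tfrac14\Big(1+\sqrt{13+4\sqrt5}\Big).
\end{equation}
Their exponent comes from a sixth order differential system. An exponent for a related lattice model had been found in a similar way by Pete \cite{pete}. We are not aware of a determination of the dimension for any $N\ge3$, nor of a result that holds for all $q$ simultaneously.

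Our objective is to remove both restrictions. Write $(z)_k=z(z+1)\cdots(z+k-1)$, with $(z)_0=1$, and define $a_0,\dots,a_{2N}$ and the polynomial $P_N$ by
\begin{equation}\label{poly}
 \Big(1+w+\frac{w^2}2\Big)^N=\sum_{k=0}^{2N}a_kw^k,\qquad
 P_N(z)=\sum_{k=0}^{2N}a_k\,(-z)_k .
\end{equation}
For $0<z<1$ and $k\ge1$ we have $(-z)_k<0$. Hence $P_N(\frac12)<1-\frac N2\le0$, while $P_N(0)=1$. Let $\lambda=\lambda(N)$ be the smallest positive zero of $P_N$, so that $0<\lambda<\frac12$, and set
$$
 d=d(N)=N-\frac{1+\lambda}{2}.
$$
We write $\dim_H$, $\dim_P$ and $\dim_M$ for Hausdorff, packing and Minkowski dimension. A {\em box} is a product of intervals. The main result is the following.

\begin{thm}\label{main}
With probability one, the following holds for every $q\in\R$ and every $q$-bubble $B$ of $Y$:
$$
 \dim_H\partial B=\dim_P\partial B=d .
$$
Moreover, if $Q$ is an open box with compact closure in $T$ that meets both $B$ and $\{Y<q\}$, then
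$$
 \dim_H(\partial B\cap Q)=\dim_M(\partial B\cap Q)=d .
$$
\end{thm}

Since $4P_2(z)=(z^2-5z+3)^2-5$, the number $d(2)$ is \eqref{DMvalue}. In three parameters,
$$
 8P_3(z)=z^6-21z^5+163z^4-575z^3+904z^2-496z+8,
$$
which gives $\lambda(3)\simeq0.016628$ and $d(3)\simeq2.49169$. As $N\to\infty$, $\lambda(N)\sim2^N/(e\,(2N-1)!)$ (Remark \ref{asym}).

The condition that $Q$ meet $\{Y<q\}$ is needed because all levels are allowed: a strict local minimum of $Y$ is an isolated point of the boundary of a bubble. Working with the sheet on the closed orthant would not change the first statement, since the coordinate hyperplanes have dimension $N-1<d$.

We also treat sets of levels, in the spirit of the uniform results on inverse images of Monrad and Pitt \cite{MP}. For $F\subset\R$, let $\Gamma(F)$ be the union of the boundaries of all $q$-bubbles with $q\in F$.

\begin{thm}\label{levels}
With probability one, for every nonempty Borel set $F\subset\R$,
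$$
 \dim_H\Gamma(F)=d+\tfrac12\dim_HF .
$$
In particular, the points that lie on the boundary of some bubble form a set of dimension $N-\lambda/2$.
\end{thm}

In Section \ref{sec2}, we solve the gambler's ruin problem for ABM. We use an $N$-parameter form of the algorithm of \cite{DW}, and show that it carries a family of martingales that generalize those of Az\'ema and Yor \cite{AY}. Optional stopping produces $P_N$, and with it the law of the height of a bubble.

In Section \ref{sec3}, we pass from heights to escape probabilities, as is done in \cite{DM}, and we bound all moments of the volume of the set of points close to the boundary of a large bubble. Section \ref{sec4} deduces the upper bounds. Section \ref{sec5} gives a matching lower estimate for ABM, and Section \ref{sec6} uses it to build a Cantor set in the boundary of each bubble.

As in \cite{kendall,DW0,DM}, the sheet is handled by local approximation with an ABM. The new point is that we only use one such approximation between scales $r$ and $\rho\geq c\,r^{3/2}$. The error is then much smaller than $\sqrt\rho$, and can be absorbed by a slight change of level. The estimates for ABM fail with probability smaller than any power of $r$. They therefore hold at all locations, levels and scales at once, and no independence between scales is required. The method loses factors $r^{o(1)}$, and we do not obtain an exact Hausdorff measure function for $\partial B$.

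\medskip
\noindent{\em Conventions.} Distances are in the maximum norm $|\cdot|$, $\vol$ is Lebesgue measure, and $e_1,\dots,e_N$ is the canonical basis. All ABM's have speeds in a fixed interval $[1/\Lambda,\Lambda]$, and all estimates are uniform over such speeds. Events indexed by a small parameter $\ep$ are {\em negligible} if, for every $k$, their probability is $O(\ep^k)$, uniformly in the other parameters indicated. This notion is unchanged if $\ep$ is replaced by a positive power of $\ep$. We use that $Y$ is a.s.\ H\"older continuous of every order less than $\frac12$ on compact sets \cite{OP}, and is unbounded above and below.

\section{Gambler's ruin with $N$ parameters}\label{sec2}

Let $X$ be an ABM and $x>0$. Let $B_x$ be the component of $\{x+X>0\}$ that contains the origin, and let $H^*=\sup_{B_x}(x+X)$ be its height.

\begin{thm}\label{ruin}
(a) For $y\ge x$,
$$
 (x/y)^\lambda\le P\{H^*>y\}\le\frac2\lambda\,(x/y)^\lambda .
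$$
(b) For $z\le0$, $E((H^*/x)^z)=1/P_N(z)$.
\end{thm}

\noindent{\em The exploration algorithm}
\medskip

We call the $2N$ independent Brownian motions $(Z_i(\pm u),\ u\ge0)$ the {\em arms}, and label them $(i,\pm)$. At any time, the algorithm has explored a box $R=\prod_i[-L_i^-,L_i^+]$, initially $\{0\}$. Set
$$
 M_i=\max_{[-L_i^-,L_i^+]}Z_i,\qquad H=x+\sum_iM_i,\qquad D_i^\pm=M_i-Z_i(\pm L_i^\pm).
$$
The {\em slack} of the arm $(i,\pm)$ is
$$
 H-D_i^\pm=y_i+Z_i(\pm L_i^\pm),\qquad\text{where } y_i=x+\sum_{k\ne i}M_k .
$$
It is the maximum of $x+X$ over the corresponding face of $R$.

The arms are selected in a fixed cyclic order that begins with $(2,+)$, $(1,+)$. A {\em stage} consists in increasing the length $L_i^\pm$ of the selected arm at unit rate until its slack is $0$. Nothing happens if this slack is already $0$.

During a stage, the slack of the running arm moves as a Brownian motion, that of the opposite arm is constant, and the other slacks are nondecreasing. So each stage ends, and $0\le D_i^\pm\le H$ at all times. By the strong Markov property, at any stopping time of the algorithm, the increments of the arms beyond $R$ are independent Brownian motions, independent of the past.

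\begin{lemma}\label{algo}
(a) At all times, $|Z_i|\le H$ and $M_i-Z_i\le H$ on $[-L_i^-,L_i^+]$.

(b) At all times, some point $m\in R$ with $x+X(m)=H$ is joined to $0$ by a path in $R$ along which $x+X>0$.

(c) A.s., if $H$ stays bounded, then $R$ increases to a compact box that contains $B_x$, and all slacks tend to $0$. In all cases, $H$ increases to $H^*$.
\end{lemma}

\begin{proof}
An arm of $Z_i$ only moves past a point when its slack there is positive, and $y_i$ is nondecreasing. Therefore $y_i+Z_i>0$ on $]-L_i^-,L_i^+[$, and $y_i+Z_i\geq0$ at the endpoints. Since $y_i+M_i=H$, this gives (a).

Suppose that (b) holds at the beginning of a stage, and that the running arm has since increased $M_i$. Move the $i$-th coordinate of $m$ to the position of the new maximum. Along this segment, $x+X=y_i+Z_i>0$. This proves (b) by induction.

If $H$ stays bounded, then so does $R$, by (a) and because the arms are unbounded. Each slack then converges, and it vanishes once in every cycle, so its limit is $0$. Thus $x+X\le0$ on the boundary of the limiting box, which consequently contains $B_x$. Together with (b), this proves (c).
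\end{proof}

\noindent{\em A family of martingales}
\medskip

Let $\partial$ denote differentiation in $H$, with the $D_i^\pm$ held fixed. For $z\in\R$, set
\begin{equation}\label{Phi}
 \Phi_z=\Big[\prod_{i=1}^N\Big(1-\frac{D_i^++D_i^-}2\,\partial+\frac{D_i^+D_i^-}2\,\partial^2\Big)\Big]H^z .
\end{equation}
For a single arm, the analogous expression is the Az\'ema--Yor martingale $f(H)-Df'(H)$.

\begin{lemma}\label{mart}
During each stage, $\Phi_z$ is a local martingale.
\end{lemma}

\begin{proof}
Suppose that $(i,+)$ is running. Then $dH=dD_i^-=dM_i$ and $dD_i^+=dM_i-dZ_i$, and the other variables are constant. As $\Phi_z$ is affine in $D_i^+$, It\^o's formula has no second order term. The coefficient of $dM_i$ is obtained by applying $\partial_{D_i^+}+\partial_{D_i^-}+\partial$ to \eqref{Phi}. This replaces the $i$-th factor by
$$
 \Big(-\partial+\frac{D_i^++D_i^-}2\partial^2\Big)+\Big(\partial-\frac{D_i^++D_i^-}2\partial^2+\frac{D_i^+D_i^-}2\partial^3\Big)=\frac{D_i^+D_i^-}2\,\partial^3 .
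$$
Since $M_i$ only increases when $D_i^+=0$, the $dM_i$ term vanishes.
\end{proof}

Put $\delta_i^\pm=D_i^\pm/H\in[0,1]$, and let $a_k(\delta)$ be the coefficient of $w^k$ in
$$
 \prod_i\Big(1+\frac{\delta_i^++\delta_i^-}2\,w+\frac{\delta_i^+\delta_i^-}2\,w^2\Big).
$$
Because $(-\partial)^kH^z=(-z)_kH^{z-k}$,
\begin{equation}\label{Phi2}
 \Phi_z=H^z\sum_{k=0}^{2N}(-z)_k\,a_k(\delta).
\end{equation}
In particular, $\Phi_z=x^z$ at the start, and $\Phi_z=P_N(z)H^z$ when all slacks are $0$.

We have $a_0(\delta)=1$, $0\le a_k(\delta)\le a_k$, and $(-\lambda)_k<0$ for $k\ge1$. So $\Phi_\lambda\le H^\lambda$. Since $P_N(\lambda)=0$, we also have
$$
 \Phi_\lambda=H^\lambda\sum_{k\ge1}|(-\lambda)_k|\,(a_k-a_k(\delta)).
$$
Keeping only the term $k=1$, we obtain
\begin{equation}\label{sandwich}
 \frac\lambda2\,H^{\lambda-1}\sum_{i,\pm}(H-D_i^\pm)\ \le\ \Phi_\lambda\ \le\ H^\lambda .
\end{equation}

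\begin{proof}[Proof of Theorem \ref{ruin}]
Fix $y>x$ and stop the algorithm if $H$ reaches $y$. The values of $\Phi_\lambda$ at the ends of the stages then form a bounded martingale. If $H$ never reaches $y$, its limit is $0$ by Lemma \ref{algo}(c). If $H$ reaches $y$, then the running arm has $D=0$ at that time, and the limit belongs to $[\frac\lambda2y^\lambda,y^\lambda]$ by \eqref{sandwich}. So the bounds in (a) hold for the probability that $H$ reaches $y$. They are continuous in $y$, and (a) follows.

In particular, $H^*<\infty$ a.s. For $z\le0$, $\Phi_z$ is bounded by \eqref{Phi2}, and converges to $P_N(z)(H^*)^z$. This gives (b).
\end{proof}

We note for later use that the same argument, started at the end of a given stage, shows that if $H<y$ at that time, then
\begin{equation}\label{cond}
 P\{H\text{ reaches }y\mid\text{past}\}\ge y^{-\lambda}\Phi_\lambda .
\end{equation}

\begin{remark}
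For $N=2$, the zeros $\lambda_1<\dots<\lambda_4$ of $P_2$ are the four exponents in \cite[Theorem 2.1]{DM}. By (b), $\log(H^*/x)$ is a sum of independent exponential variables with these rates. Hence, for $x<1$,
$$
 P\{H^*>1\}=\sum_{k=1}^4x^{\lambda_k}\prod_{j\ne k}\frac{\lambda_j}{\lambda_j-\lambda_k}.
$$
The leading coefficient is about $1.210$, whereas the arXiv version of \cite{DM} gives $0.939$. The coefficients listed there yield about $0.87$ at $x=\frac12$, although the four half-axes alone give $\frac{15}{16}$. The reason is that the transition formula of that paper is also used at Stage 2, when the vertical line is still unexplored. Its exponents and dimension theorems are not affected.
\end{remark}

\begin{remark}\label{asym}
The equation $P_N(\lambda)=0$ reads $1/\lambda=\sum_{k\ge1}a_k(1-\lambda)_{k-1}$. The term $k=2N$ shows that $N\lambda\to0$, so $1/\lambda\sim\sum_{k\geq1}a_k(k-1)!$. Now $2^Na_{2N-j}$ is the coefficient of $w^j$ in $(1+2w+2w^2)^N$. It is at most $(2N)^j/j!$, and is equivalent to this for fixed $j$. Thus $2^Na_{2N-j}(2N-1-j)!/(2N-1)!$ tends to $1/j!$ and is at most $(2e)^j/j!$. Summing over $j$ gives $1/\lambda\sim e\,2^{-N}(2N-1)!$.
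\end{remark}

\section{ABM: Escape probabilities and moment bounds}\label{sec3}

The probability that an arm stays in $[-v,v]$ for one unit of time is at most $Ce^{-c/v^2}$. Therefore,
\begin{equation}\label{smallball}
 \text{for } v=1/\log(1/\ep),\quad\{\text{some arm stays in }[-v,v]\text{ on }[0,1]\}\text{ is negligible.}
\end{equation}

\begin{lemma}\label{escape}
For $0<\mu<\lambda$, there is $C<\infty$ such that for all $\ep,\delta>0$,
$$
 P\{B_\ep\not\subset\,]-\delta,\delta[^N\}\le C(\ep/\sqrt\delta)^\mu .
$$
\end{lemma}

\begin{proof}
By scaling, we may assume that $\delta=1$ and that $\ep$ is small. By Lemma \ref{algo}, the event implies that $H^*>v$ or that the event in \eqref{smallball} occurs. Now apply Theorem \ref{ruin}(a).
\end{proof}

The event in Lemma \ref{escape} depends only on $X$ restricted to $[-\delta,\delta]^N$.

For $p\in\R$ and $\ep>0$, let $A(p,\ep)$ be the set of $t\in[2,3]^N$ such that $|X(t)-p|\le\ep$ and the component of $\{X>X(t)-\ep\}$ containing $t$ is not contained in $t+\,]-1,1[^N$. The next estimate is used for both the upper and the lower bound.

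\begin{prop}\label{moments}
For $\nu<1+\lambda$, the event $\{\vol A(p,\ep)>\ep^\nu\}$ is negligible, uniformly in $p$.
\end{prop}

\begin{proof}
Choose $\mu\in\,]0,\lambda[$ with $1+\mu>\nu$. By Markov's inequality, it suffices to show that for every $k\geq1$,
\begin{equation}\label{kmom}
 E\big((\vol A(p,\ep))^k\big)\le C_k\,\ep^{(1+\mu)k}.
\end{equation}
Take $t^1,\dots,t^k\in[2,3]^N$ whose $i$-th coordinates are distinct for each $i$, labelled so that $t^1_1<\dots<t^k_1$. Let $g_{i,1},\dots,g_{i,k-1}\in\,]0,1]$ be the lengths of the gaps between consecutive $i$-th coordinates. Let $\delta_j$ be one third of the product of the lengths of all gaps, in all directions, that are adjacent to a coordinate of $t^j$. For each $i$, the windows $[t^j_i-\delta_j,t^j_i+\delta_j]$, $j=1,\dots,k$, are disjoint. They do not overlap $[0,1]$ or the middle third of any gap.

Let $E_j$ be the event that the component of $\{X>X(t^j)-\ep\}$ containing $t^j$ leaves $t^j+\,]-\delta_j,\delta_j[^N$. It depends only on increments within the windows of $t^j$, so the $E_j$ are independent. Each gap is adjacent to two points, so Lemma \ref{escape} gives
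$$
 P(E_1\cap\dots\cap E_k)\le C\ep^{\mu k}\prod_{i,l}g_{i,l}^{-\mu}.
$$

Let $\xi_1=Z_1(1)$, and for $j\ge2$, let $\xi_j$ be the increment of $Z_1$ over the middle third of $[t_1^{j-1},t_1^j]$. Let $\mathcal G$ be generated by $Z_2,\dots,Z_N$ and the increments of $Z_1$ outside these $k$ intervals. Then $E_j\in\mathcal G$, the $\xi_j$ are independent of each other and of $\mathcal G$, and $X(t^j)-(\xi_1+\dots+\xi_j)$ is $\mathcal G$-measurable. Integrating successively over $\xi_k,\dots,\xi_1$, we get
$$
 P\{|X(t^j)-p|\le\ep\text{ for all }j\mid\mathcal G\}\le C\ep^k\prod_lg_{1,l}^{-1/2}.
$$
It follows that
$$
 P\{t^1,\dots,t^k\in A(p,\ep)\}\le C\ep^{(1+\mu)k}\prod_lg_{1,l}^{-1/2}\prod_{i,l}g_{i,l}^{-\mu}.
$$
Since $\mu+\frac12<1$, the product is integrable over $(t^1,\dots,t^k)$. This proves \eqref{kmom}.
\end{proof}

\section{Upper bound on the dimension}\label{sec4}

We begin with the local decomposition of the sheet, in the form that we need.

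\begin{lemma}\label{approx}
Let $K\subset T$ be compact. There is $\Lambda$ such that, for $s\in K$ and small $r$, there is an ABM $X_{s,r}$ on $[-5,5]^N$ with speeds in $[1/\Lambda,\Lambda]$ for which
\begin{equation}\label{close}
 \sup_{|u|\le5}\Big|\frac{Y(s+ru)-Y(s)}{\sqrt r}-X_{s,r}(u)\Big|\le r^{1/3},
\end{equation}
except on an event that is negligible as $r\downarrow0$, uniformly in $s$.
\end{lemma}

\begin{proof}
If $Y$ is an ABM, there is no error. For the sheet, let $s'=s-5r(1,\dots,1)$. For $v\in[0,10r]^N$, write $W(s'+v)=\sum_{S\subset\{1,\dots,N\}}W_S(v)$, where $W_S(v)$ is the white noise measure of
$$
 \prod_{i\in S}\,]s'_i,s'_i+v_i]\times\prod_{i\notin S}[0,s'_i].
$$
The $W_{\{i\}}$ are independent Brownian motions in $v_i$, with speeds $\prod_{k\ne i}s'_k$. Set
$$
 X_{s,r}(u)=r^{-1/2}\sum_i\big(W_{\{i\}}(5r+ru_i)-W_{\{i\}}(5r)\big).
$$
For $|S|\ge2$, $W_S$ is a bounded multiple of a Brownian sheet with $|S|$ parameters. By scaling, $\sup|W_S|$ is $O(r)$ in every $L^k$. So the left-hand side of \eqref{close} is $O(r^{1/2})$ in every $L^k$.
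\end{proof}

Fix a compact set $K\subset T$ and $b>0$. For an interval $I$, let $n_m(I)$ be the number of closed dyadic cubes of side $2^{-m}$ that meet $K\cap\partial B$ for some $q$-bubble $B$ with $q\in I$ and diameter at least $b$.

\begin{prop}\label{upper}
Fix $\eta>0$. A.s., there is $C<\infty$ such that $n_m(I)\le C\,2^{m(d+\eta)}$ for all $m\geq1$ and all intervals $I$ of length at most $2^{-m/2}$.
\end{prop}

\begin{proof}
Choose $\beta\in\,]0,\frac12[$ and $\nu<1+\lambda$ with $N-\beta\nu<d+\eta$. Set
$$
 m'=\lceil2m/3\rceil,\qquad\rho=2^{-m},\qquad r=2^{-m'},\qquad\ep=(\rho/r)^\beta .
$$
Then $\ep$ is of order $r^{\beta/2}$, so $r^{1/3}=o(\ep)$. Also, $\ep\sqrt r$ is of order $\rho^{(1+\beta)/3}$, and $(1+\beta)/3<\frac12$. Hence $\sqrt\rho$, and the oscillation of $Y$ over distances $2\rho$ near $K$, are both $o(\ep\sqrt r)$.

Write the dyadic cubes of side $r$ that meet $K$ in the form $s+r[2,3]^N$. We apply Lemma \ref{approx} (on a neighborhood of $K$), Proposition \ref{moments} and the Borel--Cantelli lemma. A.s., for all large $m$, for all these cubes and all $p\in\frac\ep2\Z$ with $|p|\le1/r$, inequality \eqref{close} holds and the set $A(p,\ep)$ of $X=X_{s,r}$ has volume at most $\ep^\nu$.

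Fix such an $m$, an interval $I$ of length at most $\sqrt\rho$, a point $q_0\in I$, and a cube $s+r[2,3]^N$ that contains a cube counted in $n_m(I)$. Choose $p\in\frac\ep2\Z$ within $\ep/4$ of $(q_0-Y(s))/\sqrt r$. As $Y$ is bounded near $K$, $|p|\le1/r$.

Let $s+ru$ belong to any counted subcube, and let $B$ be a corresponding bubble. Then $|Y(s+ru)-q_0|=o(\ep\sqrt r)$, so $|X(u)-p|\le\ep$ by \eqref{close}. Go from $s+ru$ in a straight line to a point of $B$ at distance at most $2\rho$. Then continue inside $B$ until the distance from $s+ru$ is $r$, which is possible once $2r<b$. Along this path, $Y\geq q_0-o(\ep\sqrt r)$. By \eqref{close}, $X>X(u)-\ep$ along the rescaled path. Therefore $u\in A(p,\ep)$. All the $o(\cdot)$ terms here are uniform in $I$, $s$, $u$ and $B$.

Comparing volumes, we see that $s+r[2,3]^N$ contains at most $(r/\rho)^N\ep^\nu\le(r/\rho)^{d+\eta}$ counted subcubes. Consequently, for all large $m$ and all $I$ of length at most $2^{-m/2}$,
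$$
 n_m(I)\le2^{(m-m')(d+\eta)}\,n_{m'}(I).
$$
Iterating this inequality proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{levels} (upper bounds)]
Apply Proposition \ref{upper} for all rational $b$ and $\eta$, and for a sequence of compact sets $K$ whose interiors increase to $T$. Taking $I=\{q\}$, we see that a.s., $\partial B\cap K$ has upper Minkowski dimension at most $d$ for all bubbles $B$ and all compact $K$. Hence $\dim_H\partial B\le\dim_P\partial B\le d$.

If $\kappa>\dim_HF$, cover $F$ by intervals $I_l$ of lengths $2^{-m_l/2}$ with $\sum_l2^{-m_l\kappa/2}$ arbitrarily small. The cubes counted in the $n_{m_l}(I_l)$ cover the part of $\Gamma(F)\cap K$ that comes from bubbles of diameter at least $b$. The sum of their sides raised to the power $d+\eta+\kappa/2$ is at most $C\sum_l2^{-m_l\kappa/2}$. Therefore $\dim_H\Gamma(F)\le d+\frac12\dim_HF$.
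\end{proof}

\section{ABM: Lower bounds on the size of the boundary}\label{sec5}

For $p<0$ and $\ep>0$, let $G(p,\ep)$ be the set of $t\in[0,3]^N$ such that
\begin{itemize}
\item[(G1)] $2\ep\le X(t)-p\le3\ep$;
\item[(G2)] $t$ is joined to $0$ by a path in $[0,5]^N$ along which $X>p+\ep$;
\item[(G3)] $X(t+ue_1)\le p-2\ep$ for some $u\in[0,\ep^2]$.
\end{itemize}
The margins in (G2) and (G3) make these properties stable under small perturbations of $X$. We first show that $G(p,\ep)$ has the expected volume with a probability that is not too small. We then improve this probability by repeated trials.

\begin{lemma}\label{trial}
Fix $\eta>0$. For all small $\ep$, there is $y\in[1,12N]$, depending only on $\ep$ and the speeds, such that
$$
 P\big\{\vol\big(G(-y,\ep)\cap[2,3]^N\big)\ge\ep^{1+\lambda+\eta}\big\}\ge\ep^\eta .
$$
\end{lemma}

\begin{proof}
Fix $t\in[2,3]^N$ and run the algorithm for $X(t+\cdot)-X(t)$, with $x=\ep$. Let $E_1$ be the event that, after the first two stages, $M_2\ge4\ep$, $H\le10\ep$ and $L_1^+\le\ep^2$. By scaling, $P(E_1)\ge c>0$. The arm $(1,+)$ has just stopped with slack $0$, so on $E_1$,
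\begin{equation}\label{drop}
 X(t+ue_1)\le X(t)-5\ep\quad\text{for some }u\in[0,\ep^2].
\end{equation}
The arm $(1,-)$ has slack at least $\ep$, so $\Phi_\lambda\ge c\ep^\lambda$ on $E_1$ by \eqref{sandwich}.

Let $v=1/\log(1/\ep)$. Let $E_2$ be the event that $E_1$ occurs, that $H$ reaches $v$, and that $R\subset[-1,1]^N$ when it first does so. By \eqref{cond}, Lemma \ref{algo}(a) and \eqref{smallball}, $P(E_2)\ge c\ep^\lambda$.

Stop the algorithm at that time. Let $E_3$ be the event that, for each arm, the increment process beyond $R$ stays above $-v/2$ on $[0,3]$ and stays in $[10,11]$ on $[1,3]$. Then $P(E_3\mid E_2)\ge cv^{2N}$.

Suppose that $E_2\cap E_3$ occurs. Let $J_k$ be the $k$-th side of $t+R$, and let $f_k=Z_k-\max_{J_k}Z_k$. Then
$$
 f(s):=\ep+X(s)-X(t)=v+\sum_kf_k(s_k).
$$
By Lemma \ref{algo}(a) and the definition of $E_3$, $f_k\ge-3v/2$ within distance $3$ of $J_k$. Also, $f_k\in[9,11]$ at points whose distance from $J_k$ is in $[1,3]$. The point $0$ is one of these.

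We construct a path from $t$ to $0$ in $[0,5]^N$ along which $f>0$. First go to the highest point of $t+R$, using Lemma \ref{algo}(b). There, all the $f_k$ vanish, and one coordinate, say the $i$-th, is at the tip of the running arm. Move this coordinate outwards by one unit; meanwhile, $f\geq v/2$. Then move the other coordinates to $0$, one after the other. Finally, move the $i$-th coordinate to $0$. During each of these last $N$ moves, the moving coordinate contributes at least $-3v/2$ to $f$. Another coordinate contributes at least $9$, and the remaining contributions are nonnegative. So $f>0$ throughout.

In addition, $\ep-X(t)=f(0)\in[9N,11N+1]$. Together with \eqref{drop}, this shows that $t\in G(-y,\ep)$ for every $y$ in the interval $[2\ep-X(t),3\ep-X(t)]$, which is contained in $[1,12N]$. Writing $V_y=\vol(G(-y,\ep)\cap[2,3]^N)$ and integrating over $t$, we obtain
$$
 \int_1^{12N}E(V_y)\,dy\ge c\,\ep^{1+\lambda}v^{2N}.
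$$
So for small $\ep$, there is $y$ with $E(V_y)\ge\ep^{1+\lambda+\eta/3}$.

On the other hand, $G(-y,\ep)\cap[2,3]^N\subset A(-y,3\ep)$. By Proposition \ref{moments}, and since $V_y\le1$,
$$
 E(V_y)\le\ep^{1+\lambda+\eta}+\ep^{1+\lambda-\eta/3}P\{V_y\ge\ep^{1+\lambda+\eta}\}+O(\ep^k)
$$
for every $k$. The conclusion follows.
\end{proof}

\begin{prop}\label{amplify}
Fix $\gamma\in\,]0,\frac1{10}[$ and set $\delta=\ep^\gamma$. Uniformly in $p\le-\delta$, the event
$$
 \Big\{\min_{[0,1]}Z_1\le p-\delta,\quad\vol G(p,\ep)<\ep^{1+\lambda+11N\gamma}\Big\}
$$
is negligible.
\end{prop}

\begin{proof}
Set $w=\delta^5$, and apply Lemma \ref{trial} with $\eta=\gamma/10$ and with $\ep/w$ in place of $\ep$. This gives a number $y$ and an event $S$, determined by the ABM on $[0,5]^N$, with probability $\pi\ge\delta^{1/10}$. We shall try to realize $S$ on many parallel lines.

\medskip
\noindent{\em Choice of the lines.} Let $J=\lfloor1/\delta\rfloor$. For $1\le j\le J$, set $u_j=j\delta^4$ and
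$$
 h_j=\sum_{i\ge2}Z_i(u_j),\qquad
 \zeta_j=\Big(\frac{Z_i(u_j+w^2u)-Z_i(u_j)}w,\ 0\le u\le5,\ i\ge2\Big).
$$
Call $j$ {\em good} if the conditional probability of $S$, given that the last $N-1$ components of the ABM equal $\zeta_j$, is at least $\pi/2$. This occurs with probability at least $\pi/2$. Call $j$ {\em selected} if it is good and $|h_j-h_l|>\delta^4$ for all $l<j$.

Given $Z_2,\dots,Z_N$ up to time $u_{j-1}+5w^2$, the variable $h_j$ is Gaussian with variance at least $c\delta^4$, and it is independent of $\zeta_j$. So the separation condition fails with conditional probability at most $CJ\delta^2\le\frac12$, and $j$ is selected with conditional probability at least $\pi/4$. We use Chernoff's bound and a Gaussian tail estimate. Outside a negligible event, at least $J\pi/8$ indices are selected, and
\begin{equation}\label{transv}
 \sum_{i\ge2}\max_{[0,\delta^3]}|Z_i|\le\delta/2 .
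\end{equation}
From now on, we condition on $Z_2,\dots,Z_N$ with these two properties.

\medskip
\noindent{\em The trials.} For selected $j$, set $z_j=p+wy-h_j$. By \eqref{transv}, $p-\delta<z_j<0$ for small $\ep$. Let $\tau_j$ be the first time $Z_1$ hits $z_j$ in $[0,\infty[$, and set
$$
 t^j=(\tau_j,u_j,\dots,u_j),\qquad X_j(u)=\frac{X(t^j+w^2u)-X(t^j)}w,\quad u\in[0,5]^N .
$$
Say that trial $j$ {\em succeeds} if $S$ occurs for $X_j$ and $Z_1>z_j-\delta^4$ on $[\tau_j,\tau_j+5w^2]$. The second requirement fails with negligible probability, so the probability of success is at least $\pi/4$.

Success is determined by the piece of $Z_1(\tau_j+\cdot)-z_j$ up to its first visit to $-\delta^4$. The levels $z_j$ are more than $\delta^4$ apart, so these pieces are independent by the strong Markov property. The probability that no trial succeeds is therefore at most $\exp(-J\pi^2/32)$, which is negligible.

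\medskip
\noindent{\em Conclusion.} Suppose that trial $j$ succeeds and that $\min_{[0,1]}Z_1\le p-\delta$, so that $\tau_j\le1$. Along the segment from $0$ to $(0,u_j,\dots,u_j)$, we have $X\ge-\delta/2>p+\ep$. Along the segment from there to $t^j$, we have $X\ge p+wy>p+\ep$. Finally,
$$
 X(t^j+w^2u)-p=w\,(y+X_j(u)).
$$
So if $u\in[2,3]^N$ belongs to the set $G(-y,\ep/w)$ of $X_j$, then $t^j+w^2u\in G(p,\ep)$. Hence
$$
 \vol G(p,\ep)\ge w^{2N}(\ep/w)^{1+\lambda+\eta}\ge\ep^{1+\lambda+11N\gamma}.\qedhere
$$
\end{proof}

\section{Lower bound on the dimension}\label{sec6}

Fix $\theta\in\,]0,\frac14]$ and $\gamma\in\,]0,\frac1{10}[$ with $6N\gamma<d$. Set
$$
 \alpha=\theta\gamma/2,\qquad r_n=\exp(-(1+2\theta)^n).
$$
Let $B$ be a $q$-bubble. We call $s\in B$ an {\em $n$-crossing point} of $B$ if, for some $e\in\{\pm e_1,\dots,\pm e_N\}$ and some $u\in[0,r_n]$,
$$
 Y(s)\ge q+r_n^{1/2+\alpha}\qquad\text{and}\qquad Y(s+ue)\le q-r_n^{1/2+\alpha}.
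$$
We show that each crossing point gives rise to many crossing points at the next scale, and then that every bubble has crossing points.

\begin{prop}\label{branch}
Let $K\subset T$ be compact. A.s., the following holds for all large $n$, simultaneously for all $q$ and all $q$-bubbles $B$. If $s\in K$ is an $n$-crossing point of $B$, then there are at least $(r_n/r_{n+1})^{d-6N\gamma}$ points within distance $4r_n$ of $s$ that are $(n+1)$-crossing points of $B$ and are at mutual distances at least $20r_{n+1}$.
\end{prop}

\begin{proof}
Write $r=r_n$, $\ep=r^\theta$ and $\delta=\ep^\gamma=r^{2\alpha}$, so that $r_{n+1}=r\ep^2$. Consider all points $s_0\in r^3\Z^N$ within distance $r^3$ of $K$, all $p\in r^{1/3}\Z\cap[-1/r,-\delta]$, and all permutations and reflections of the coordinates. The number of choices is bounded by a power of $1/r$. By the Borel--Cantelli lemma, a.s., for all large $n$ and all these choices, $X=X_{s_0,r}$ satisfies \eqref{close}, and the event in Proposition \ref{amplify} does not occur.

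Let $s$ be as in the statement, and orient the coordinates so that $e=e_1$. Choose $s_0$ within $r^3$ of $s$. Displacements of size $r^3$ change $Y$ by $O(r)$, so $s_0\in B$. Choose $p\in r^{1/3}\Z$ within $r^{1/3}$ of $(q-Y(s_0))/\sqrt r$. By \eqref{close},
\begin{equation}\label{transfer}
 \Big|\frac{Y(s_0+rt)-q}{\sqrt r}-(X(t)-p)\Big|\le2r^{1/3}<\ep\qquad\text{for }|t|\le5 .
\end{equation}
The definition of a crossing point gives
$$
 p\le-r^\alpha+O(r^{1/3})\le-\delta,\qquad
 \min_{0\le u\le1}X(ue_1)\le p-r^\alpha+O(r^{1/3})\le p-\delta .
$$
Also $p\ge-1/r$, because $Y$ is bounded near $K$. Therefore $\vol G(p,\ep)\ge\ep^{1+\lambda+11N\gamma}$.

Let $t\in G(p,\ep)$. By \eqref{transfer} and (G2), $s_0+rt\in B$. Since $\ep\sqrt r=r_{n+1}^{1/2}$, properties (G1) and (G3) show that $s_0+rt$ is an $(n+1)$-crossing point of $B$. It is within $4r$ of $s$. Finally, a maximal $20\ep^2$-separated subset of $G(p,\ep)$ has at least
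$$
 c\,\ep^{1+\lambda+11N\gamma-2N}=c\,\ep^{-2d+11N\gamma}\ge(\ep^{-2})^{d-6N\gamma}
$$
points.
\end{proof}

\noindent{\em Existence of crossing points}
\medskip

In the next two lemmas, $Q$ is an open box with compact closure in $T$ that meets both the $q$-bubble $B$ and $\{Y<q\}$. Both lemmas hold a.s., simultaneously for all such $q$, $B$ and $Q$.

\begin{lemma}\label{segment}
There are $s\in B\cap Q$ and $s'\in Q$, which differ in only one coordinate, such that $Y(s')<q$.
\end{lemma}

\begin{proof}
Fix a direction $i$ and a compact interval $I$ with rational endpoints in the $i$-th factor of $T$. Let $t'$ denote the other $N-1$ coordinates, and let $\varphi(t')$ be the minimum of $Y$ over $I\times\{t'\}$.

For fixed $t'\ne t''$, we have $\varphi(t')\ne\varphi(t'')$ a.s. This is clear for ABM. For the sheet, we may assume that $[0,t'']\setminus[0,t']$ has positive volume. The white noise measure of $[0,\min I]\times([0,t'']\setminus[0,t'])$ is then a nondegenerate Gaussian variable, and $\varphi(t'')-\varphi(t')$ is the sum of this variable and an independent one. So a.s., none of the countably many continuous functions $\varphi$ is constant on a nonempty open set.

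Suppose that the conclusion fails for $Q=\prod_kQ_k$. We claim that if $B$ is dense in an open box $V=\prod_kV_k\subset Q$, then it is dense in the box obtained by replacing $V_i$ by $Q_i$. Indeed, take $I\subset Q_i$ as above, with interior meeting $V_i$. The set $U$ of $t'$ such that $I\times\{t'\}$ meets $B\cap V$ is open and dense in $\prod_{k\ne i}V_k$. By assumption, $\varphi\ge q$ on $U$, so $\varphi>q$ on a dense subset of $U$. For $t'$ in this subset, $I\times\{t'\}\subset B$. Letting $I$ increase to $Q_i$ proves the claim.

Start from a box $V\subset B\cap Q$ and apply the claim $N$ times. We find that $B$ is dense in $Q$. So $Y\ge q$ on $Q$, a contradiction.
\end{proof}

\begin{lemma}\label{seed}
There is a compact subset of $Q$ that contains an $n$-crossing point of $B$ for every large $n$.
\end{lemma}

\begin{proof}
Fix an integer $k\ge3/\alpha$. Consider $2k$ parallel segments $s^j+[0,\ell]e$ in $T$, where $e=\pm e_i$, $\ell>0$ is rational, and the $s^j$ are distinct rational points with the same $i$-th coordinate. There are countably many such families. Set
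$$
 b_j(u)=Y(s^j+ue),\qquad h=r_n^{1/2+\alpha}.
$$
Let $\tau_j(p)$ be the first time $b_j$ hits $p$. Call $j$ {\em bad for} $p$ if $\tau_j(p)\le\ell-r_n$ and $b_j>p-3h$ on $[\tau_j(p),\tau_j(p)+r_n]$. We claim that a.s., for all large $n$, there is no $p\in h\Z\cap[-1/h,1/h]$ for which all $2k$ indices are bad.

Suppose first that $Y=W$ and $e=e_i$. Then $(b_j)$ is a $2k$-dimensional Brownian motion with nonsingular covariance, whose starting point has a density. Planar Brownian motion does not hit points, so a.s., no three of the $b_j$ are ever equal at the same time. By compactness, for large $n$, there is no $p$ for which three of the $\tau_j(p)$ lie in a subinterval of $[0,\ell]$ of length $r_n$.

If all indices are bad for $p$, there are therefore $k$ bad indices whose hitting times are more than $r_n$ apart. For fixed $p$, by the strong Markov property, the existence of such indices has probability at most
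$$
 (2k)^k(Ch/\sqrt{r_n})^k\le C'r_n^3 .
$$
There are $O(r_n^{-2})$ values of $p$, so the claim follows from the Borel--Cantelli lemma.

This argument is valid for Lebesgue-almost every starting point of $(b_j)$. If $Y=W$ and $e=-e_i$, then by reversibility, the law of $(b_j)$ is absolutely continuous with respect to that of the same Brownian motion started from Lebesgue measure. So the claim holds again.

If $Y$ is an ABM, the processes $b_j-Z_i(s^1_i)$ are translates of one Brownian motion by distinct constants that are independent of it. The same argument applies to them. It gives the claim with the set of values of $p$ translated by $Z_i(s_i^1)$, which is equally suitable below.

Now let $q$, $B$ and $Q$ be given. By Lemma \ref{segment} and continuity, there is a family of segments in $Q$ with $s^j\in B$ and $b_j(\ell)<q$ for all $j$. For large $n$, choose an admissible $p\in[q+h,q+2h[$. Then $b_j(0)>p$ and $\tau_j(p)\le\ell-r_n$ for all $j$, and some $j$ is not bad. The point $s^j+\tau_j(p)e$ belongs to $B$, because $b_j\ge p>q$ up to time $\tau_j(p)$. It is an $n$-crossing point, because $p-3h<q-h$.
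\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (lower bound)]
We work on the event of probability one where Lemma \ref{seed} holds and Proposition \ref{branch} holds for a sequence of compact sets whose interiors increase to $T$. Let $q$, $B$ and $Q$ be as in the theorem, and set $d'=d-6N\gamma$.

For a sufficiently large $n_0$, Lemma \ref{seed} provides an $n_0$-crossing point of $B$ such that the closed cube of radius $5r_{n_0}$ around it is contained in $Q$. Apply Proposition \ref{branch} repeatedly. This produces a tree in which each point of generation $n\geq n_0$ is an $n$-crossing point of $B$ and has at least $(r_n/r_{n+1})^{d'}$ children. Surround each point of generation $n$ by the closed cube of radius $5r_n$. The cube of a child is contained in the cube of its parent, and distinct cubes of generation $n$ are at least $10r_n$ apart.

Let $\mathcal C$ be the intersection over $n$ of the union of the cubes of generation $n$. Each cube contains a point of $B$ and a point of $\{Y<q\}$, so $\mathcal C\subset\partial B\cap Q$.

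Divide a unit mass equally among the children at each step. In the resulting measure on $\mathcal C$, a cube of generation $n$ has mass at most $(r_n/r_{n_0})^{d'}$. A set of diameter $\rho\in[r_{n+1},r_n[$ meets at most one such cube, so its mass is at most
$$
 Cr_n^{d'}\le C\rho^{d'/(1+2\theta)} .
$$
By the mass distribution principle \cite{falconer}, $\dim_H(\partial B\cap Q)\ge d'/(1+2\theta)$. Let $\theta$ and $\gamma$ tend to $0$ along a sequence, to obtain $\dim_H(\partial B\cap Q)\ge d$.

Together with Section \ref{sec4}, this proves the second statement of the theorem. Since $Y$ is unbounded below, every bubble admits a box $Q$, and the first statement follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{levels} (lower bound)]
This is the classical slicing argument, applied on the event where Theorem \ref{main} holds. There are bubbles at every level, so the case $\dim_HF=0$ is contained in that theorem.

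Otherwise, fix $0<\kappa<\dim_HF$, $0<\sigma<d$ and $0<\beta<\frac12$. By Frostman's lemma \cite{mattila}, there is a probability measure $\mu$ carried by a compact subset of $F$ such that $\mu(I)\le C|I|^\kappa$ for all intervals $I$.

By Theorem \ref{main}, each $\Gamma(\{q\})$ has positive $\sigma$-dimensional Hausdorff content. So there are a compact set $K\subset T$, $c>0$ and a set $F_1\subset F$ of positive outer measure $\mu^*(F_1)$, such that this content is at least $c$ for $\Gamma(\{q\})\cap K$ whenever $q\in F_1$.

Let $(U_l)$ be a cover of $\Gamma(F)\cap K$ by subsets of $K$, with diameters $|U_l|$. Each $Y(U_l)$ lies in a closed interval $I_l$ of length at most $C|U_l|^\beta$. For $q\in F_1$, the sets $U_l$ with $q\in I_l$ cover $\Gamma(\{q\})\cap K$, so $\sum_l|U_l|^\sigma1_{I_l}(q)\ge c$. Integration with respect to $\mu$ gives
$$
 c\,\mu^*(F_1)\le C\sum_l|U_l|^{\sigma+\beta\kappa}.
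$$
Hence $\dim_H\Gamma(F)\ge\sigma+\beta\kappa$. It remains to let $\sigma\uparrow d$, $\beta\uparrow\frac12$ and $\kappa\uparrow\dim_HF$.
\end{proof}

\end{document}
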